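\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Ax--Schanuel and Algebraic Cycle Loci\\ in Positive Characteristic}
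\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f:X\to S$ be a smooth projective family over a finite field. We study the subvarieties of $S$ along which the monodromy of $f$ drops, such as the loci carrying extra algebraic cycles. We prove an Ax--Schanuel theorem for arbitrary $F$-isocrystals, with no restriction on the prime, the slopes, or the origin of the isocrystal. It implies a geometric Zilber--Pink theorem in characteristic $p$, and an Ax--Schanuel inequality for the Serre--Tate coordinates of $\mathcal{A}_g$. When the monodromy group is simple, we show that the locus where its Lie algebra has a Newton slope greater than two contains only finitely many maximal subvarieties with smaller infinite monodromy. This is a characteristic $p$ counterpart of a theorem of Baldi, Klingler and Ullmo, and it applies to hypersurfaces at every prime.
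\end{abstract}

\tableofcontents

\section{Introduction}

Let $f:X\to S$ be a smooth projective family over a finite field of characteristic $p$. If the fibres above a subvariety $Z\subset S$, or their self-products, carry a family of algebraic cycles, then the monodromy along $Z$ fixes a cohomological tensor. We ask how the subvarieties with such a constraint on their monodromy are distributed in $S$.

Over $\mathbb{C}$ there is a good answer. Baldi, Klingler and Ullmo \cite{BKU} proved a geometric Zilber--Pink theorem for variations of Hodge structure. They deduced that, for simple monodromy and level at least three, the Hodge locus of positive period dimension is algebraic. Their main tool is the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. Urbanik \cite{Urb} used jets of period maps to carry the non-density statement over to the integral model of a family in characteristic zero. He treats ordinary cycle loci, under a semisimplicity condition and for full orthogonal or symplectic monodromy. The transcendence input there is still the complex one. The method therefore applies to families that lift to characteristic zero, and to primes outside an unspecified finite set.

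The difficulty in working at a given prime is that derivatives do not see $p$-th powers. The Hodge flag of a non-constant family may have zero derivative, and a general local system has no Hodge flag at all. We use the slope filtration instead. Over a separably closed field, the failure of this filtration to split is measured by a unipotent group, which will play the part of the period domain. This group can only shrink under an inseparable field extension. Our main theorem bounds how much it shrinks by the number of differentials that the extension kills.

\subsection{Non-Density Criteria}

Put $k=\overline{\mathbb{F}}_p$. Subvarieties are irreducible and defined over $k$, and $S$ is smooth and connected.

\begin{defn}
A \emph{compatible pair} $(\mathbb{V},M)$ on $S$ consists of a pure lisse $\overline{\mathbb{Q}}_\ell$-sheaf $\mathbb{V}$ and an overconvergent $F$-isocrystal $M$ with $\overline{\mathbb{Q}}_p$-coefficients, on a model of $S$ over a finite field, having the same Frobenius characteristic polynomials under a fixed isomorphism $\overline{\mathbb{Q}}_\ell\simeq\overline{\mathbb{Q}}_p$.
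\end{defn}

The cohomology of $f$ in a fixed degree, and its primitive part, give compatible pairs in which $M$ has coefficients in $\mathbb{Q}_p$ \cite{KM,Amb}. By the existence of crystalline companions \cite{Abe,Ked}, every irreducible $\mathbb{V}$ with determinant of finite order belongs to a compatible pair.

For a subvariety $Z$, let $\bH_Z$ be the identity component of the geometric monodromy group of $\mathbb{V}$ on the smooth locus of $Z$. The Lie algebra of the corresponding group for $M$ defines a sub-$F$-isocrystal of $\End(M)$ on this locus. We write $\fh_Z=\bigoplus_\lambda\fh_Z^\lambda$ for its generic slope decomposition. The \emph{level} at a point $s\in S$ is the largest slope at $s$ of the isocrystal attached in this way to $S$ itself.

\subsubsection{The Case of High Level}

\begin{thm}\label{levelthm}
Let $(\mathbb{V},M)$ be a compatible pair with $\bH_S$ almost simple, and let $S^\circ\subset S$ be the open locus where the level is greater than $2$. Among the closed subvarieties $Z\subset S^\circ$ with $\bH_Z\notin\{1,\bH_S\}$, only finitely many are maximal. In particular, if the level exceeds $2$ at one point, the subvarieties with $\bH_Z\notin\{1,\bH_S\}$ are not Zariski dense in $S$.
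\end{thm}

No lift to characteristic zero is assumed, and there is no condition on $p$, on the type of $\bH_S$, or on ordinarity. We make no claim of uniformity in $p$; that feature of \cite{Urb} is not recovered here.

\begin{cor}\label{hypcor}
Let $p$ be any prime, let $n\geq3$ and $d\geq n+2$, and let $S$ parametrize the smooth hypersurfaces of degree $d$ in $\mathbb{P}^{n+1}_k$. There is a proper closed subset of $S$ containing every subvariety on which the monodromy of the primitive cohomology is infinite, with identity component smaller than the full symplectic or special orthogonal group.
\end{cor}

This closed subset thus contains every locus with infinite monodromy over which some self-product of the family carries a cycle whose class is not $\bH_S$-invariant.

\subsubsection{The Case of Atypical Loci}

In low level, as for $\mathcal{A}_g$, special subvarieties can be dense, and one has to single out the atypical ones. Suppose $M$ has coefficients in $\mathbb{Q}_p$. Define the \emph{period dimension}
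\[ \delta(Z)=\sum_{\lambda<0}|\lambda|\,\dim\fh_Z^\lambda , \]
and call $Z$ \emph{atypical} if $\delta(S)-\delta(Z)>\dim S-\dim Z$. A \emph{covering family} is a locally closed subvariety $\cZ\subset S\times T$ which dominates $S$ and is smooth and surjective over the variety $T$ with connected fibres $\cZ_t$. Let $e_0$ be the largest fibre dimension of a covering family whose fibres have finite monodromy. The condition $e_0=0$ corresponds to generic finiteness of a period map.

\begin{thm}[Geometric Zilber--Pink]\label{zpthm}
Let $(\mathbb{V},M)$ be a compatible pair, with $M$ having coefficients in $\mathbb{Q}_p$.
\begin{itemize}
\item[(i)] Fix integers $e$ and $c$. If the subvarieties $Z$ with $\dim Z\geq e$ and $\delta(Z)-\dim Z\leq c$ are Zariski dense in $S$, then there is a covering family all of whose fibres satisfy these two inequalities.
\item[(ii)] If $\bH_S$ is almost simple, the atypical subvarieties of dimension greater than $e_0$ are not Zariski dense in $S$.
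\end{itemize}
\end{thm}

\begin{rem}
In (i) the given subvarieties need not lie in finitely many families. The graphs of the powers of Frobenius in a self-product give counterexamples, as in the example of Bays and Zilber recalled in \cite[\S1.3]{Kow26}.
\end{rem}

\subsection{The Ax--Schanuel Theorem}

Now let $M$ be any $F$-isocrystal. Call a field $K\supset k$ \emph{admissible} if it is separably closed and $d(K):=\dim_K\Omega^1_K$ is finite. Its \emph{field of constants} is $\bigcap_nK^{p^n}$. Over such a field the monodromy group $U_K(M)$ of $M$ is unipotent, and its Lie algebra $\fu_K$ is an $F$-isocrystal over $k$ with negative slopes (\S\ref{unipsec}). For any $F$-isocrystal $N$ over $k$ we write $N^\lambda$ for its part of slope $\lambda$, and put $\delta(N)=-\sum_\lambda\lambda\dim N^\lambda$.

\begin{thm}[Ax--Schanuel]\label{axthm}
Let $K\subset L$ be admissible fields with the same constants, and let $M$ be an $F$-isocrystal over $K$. Then all slopes of $\fu_K/\fu_L$ lie in $[-1,0)$, and
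\[ d(K)\ \geq\ \operatorname{rank}\left(\Omega^1_K\otimes_KL\to\Omega^1_L\right)+\delta(\fu_K/\fu_L). \]
\end{thm}

This has the shape of Ax's inequality \cite{Ax}. To state its geometric form, let $M$ be defined on $S$. A \emph{formal germ} $Y$ at $s\in S(k)$ is an integral closed subscheme of $\Spec\widehat{\mathcal{O}}_{S,s}$. If $Y$ is a formal germ or a subvariety, write $\fu_Y$ for the Lie algebra attached to a separable closure of its function field, and put $\delta(Y)=\delta(\fu_Y)$. By Lemma \ref{paralem} this agrees with the period dimension above.

\begin{cor}\label{axcor}
If $Y$ is a formal germ with Zariski closure $Z$, then
\[ \dim Z-\dim Y\ \geq\ \delta(Z)-\delta(Y), \]
and $\fu_Y$ contains the whole part of $\fu_Z$ of slope less than $-1$.
\end{cor}

The last assertion is what makes high level special. In level one we obtain the following.

\begin{cor}\label{stcor}
Let $A\to S$ be an ordinary principally polarized abelian scheme of dimension $g$, let $M$ be its first crystalline cohomology, and put $m=g(g+1)/2$.
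\begin{itemize}
\item[(i)] Let $q_1,\dots,q_m$ be the Serre--Tate coordinates at $s$. For every formal germ $Y$ at $s$, with Zariski closure $Z$,
\[ \operatorname{trdeg}_k\,k(Z)\left(q_1|_Y,\dots,q_m|_Y\right)\ \geq\ \dim Y+\delta(Z). \]
If $\bH_Z=\Sp_{2g}$ then $\delta(Z)=m$.
\item[(ii)] Suppose that $S$ is a subvariety of $\mathcal{A}_g$, with a level structure, and that $\bH_S=\Sp_{2g}$. Then one proper closed subset of $S$ contains all positive-dimensional formal germs $Y$, at all points, which lie in a formal subtorus of the Serre--Tate torus of codimension greater than $\dim S-\dim Y$.
\end{itemize}
\end{cor}

Ordinary reductions of Shimura subvarieties are formally unions of subtori \cite{Noot}, so (ii) covers the atypical intersections of $S$ with them.

\vspace{0.5em}

Two cases of Corollary \ref{axcor} were known. When $\dim Y=\dim Z$ it says that $\fu_Y=\fu_Z$, which is the substance of the local monodromy theorem of D'Addezio and van Hoften \cite{DvH}. For the Kummer isocrystal on $\mathbb{G}_m^n$ it is the multiplicative Ax--Schanuel inequality recently proved by Kowalski \cite[Prop.~2.2]{Kow26}. That paper also announces, in its \S6, a version of Ax's formal intersection theorem in arbitrary characteristic and further applications to unlikely intersections. Related work includes Jiang's study of Ax--Lindemann and Andr\'e--Oort for ordinary abelian varieties \cite{Jiang}, and the Ax--Schanuel theorem for the Drinfeld $j$-function \cite{BNS}.

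Several ideas below have precedents. Forcing a linear relation into $\bigcap_nL^{p^n}$ is Kowalski's version of Ax's argument \cite{Kow19}, and he combines $p$-adic limits with ultraproducts for tori in \cite[\S3]{Kow26}. Twisting by Frobenius until a differential has stable rank is in the spirit of \cite{BDP}. Descent from the perfection was applied to monodromy in \cite{DvH}. What is new is the treatment of arbitrary slopes (Proposition \ref{splitprop}) and of non-commutative monodromy (Proposition \ref{descprop}).

\section{Unipotent Monodromy}\label{unipsec}

\subsection{Isocrystals over Fields}

Let $B$ be an $\mathbb{F}_p$-algebra with a finite $p$-basis $x_1,\dots,x_d$. It has a $p$-complete flat lift $\widetilde{B}$, with a Frobenius lift such that $\varphi(x_i)=x_i^p$, and $\widetilde{B}$ embeds equivariantly in $W(B^{\perf})$. Crystals on $B$ are $\widetilde{B}$-modules with an integrable, topologically quasi-nilpotent connection \cite[\S1.3]{BM}. We write $H^0(B,M)$ for the horizontal sections of an $F$-isocrystal $M$.

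Let $\Isoc(k)$ be the category of $F$-isocrystals over $k$, and call their pullbacks \emph{constant}. By Dieudonn\'e--Manin, this category does not change if $k$ is replaced by a larger algebraically closed field. The field of constants of an admissible field $K$ is algebraically closed, and its Witt ring is the kernel of $d$ on $\widetilde{K}$.

An $F$-isocrystal $M$ over an admissible field $K$ has an increasing slope filtration, which splits uniquely over $K^{\perf}$ \cite{Katz79,DvH}. Its graded pieces are constant, because a unit-root $\varphi^b$-module over $\widetilde{K}[1/p]$ is generated by its invariants, and these are horizontal. So there is an exact tensor functor $\omega$ to $\Isoc(k)$ with $\gr M=\omega(M)_K$, and a canonical isomorphism
\[ \mathsf{s}:\omega(M)_{K^{\perf}}\xrightarrow{\ \sim\ }M_{K^{\perf}} . \]

The functor $\omega$ is a retraction onto the constant objects. By Tannaka duality relative to $\Isoc(k)$ \cite[Thm.~8.17]{Del90}, it identifies $F$-isocrystals over $K$ with the representations in $\Isoc(k)$ of an affine group scheme $U_K$ in $\Isoc(k)$. Concretely, $U_K$ is a group over $W(k)[1/p]$ with a Frobenius, and representations are required to respect Frobenius. We let $U_K(M)$ be its image in $\GL(\omega(M))$, and put $\fu_K=\Lie U_K(M)$. This group preserves the slope filtration and acts trivially on the graded pieces. So it is unipotent, and $\fu_K$ is a sub-$F$-isocrystal of $\End\omega(M)$ with negative slopes. We use three properties.

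\begin{itemize}
\item[(U1)] A morphism $a:N\to\omega(M)$ in $\Isoc(k)$ lifts to a morphism $N_K\to M$ if and only if $U_K$ fixes its image. The lift becomes $\mathsf{s}\circ a$ over $K^{\perf}$. If $K$ has constants $k$, then $H^0(K,M)=\omega(M)^{U_K}$.
\item[(U2)] Being unipotent, $U_K(M)$ is the pointwise stabilizer of its invariants in the tensor constructions on $\omega(M)$.
\item[(U3)] If $K\subset L$ are admissible then $U_L(M)\subset U_K(M)$, with equality if $L/K$ is finite.
\end{itemize}

\noindent For the equality in (U3), note that $L\subset K^{1/p^n}$ for some $n$. The $n$-th Frobenius identifies $K^{1/p^n}$ with $K$ and carries $M$ to $F^{n*}M\simeq M$. Hence the groups over $K^{1/p^n}$ and $K$ have the same dimension.

\subsection{Specialization}\label{specsec}

Suppose that $S$ is affine and \'etale over an affine space, and that $M$ has constant Newton polygon. Let $\Spec B$ be the universal pro-finite \'etale cover of $S$. As above, $\gr M$ becomes constant over $B$, say with value $V\in\Isoc(k)$, and the splitting $\mathsf{s}$ is defined over $W(B^{\perf})[1/p]$. Any map from $B$ to an admissible field $L$ then identifies $U_L(M)$ with a subgroup of $\GL(V)$.

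\begin{lem}\label{speclem}
Let $B'$ be a $B$-algebra which is a domain with a finite $p$-basis, and let $K$ be a separable closure of $\Frac B'$. For every tensor construction $M'$ on $M$, the morphism $\omega(M')^{U_K}\to M'_K$ of (U1) is defined over $B'$. Hence $U_L(M)\subset U_K(M)$ for every map from $B'$ to an admissible field $L$.
\end{lem}

\begin{proof}
A $p$-basis of $B'$ is also one of $K$, so $K\cap B'^{\perf}=B'$. Induction on $p$-adic digits gives $\widetilde{K}\cap W(B'^{\perf})=\widetilde{B}'$ inside $W(K^{\perf})$. The morphism in question has coefficients in $\widetilde{K}[1/p]$. Being a restriction of $\mathsf{s}$, it also has coefficients in $W(B'^{\perf})[1/p]$. So it is defined over $\widetilde{B}'[1/p]$, where it is horizontal and commutes with Frobenius because this holds over $K$. The last claim follows by pulling back to $L$ and using (U1) and (U2).
\end{proof}

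\section{Inseparable Splitting Fields}

In this section we prove Theorem \ref{axthm}. We fix $K\subset L$ as in its statement. Until the end of that proof, $k$ denotes their common field of constants.

\subsection{Extension Classes}

For a connected $p$-divisible group $\Gamma$ over $k$, put
\[ H(K,\Gamma)=\operatorname{Ext}^1_K(\mathbb{Q}_p/\mathbb{Z}_p,\Gamma)=\varprojlim_n H^1_{\mathrm{fl}}(K,\Gamma[p^n]). \]
This group has no nonzero element divisible by all powers of $p$. The kernel $A$ of an isogeny $\Gamma'\to\Gamma$ has $A(K)=0$, so there is an exact sequence
\begin{equation}\label{liftseq}
0\to H(K,\Gamma')\to H(K,\Gamma)\to H^1_{\mathrm{fl}}(K,A).
\end{equation}
Thus $H(K,\Gamma)$ is torsion-free. A class has at most one lift along an isogeny, and the obstruction to lifting it is an $A$-torsor. The relative Frobenius of an extension is the identity on $\mathbb{Q}_p/\mathbb{Z}_p$, so
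\begin{equation}\label{frobeq}
\mathrm{Frob}_K^*\,\xi=F_*\xi\quad\text{in }H(K,\Gamma^{(p)}).
\end{equation}
In particular $\mathrm{Frob}_K^*$ is injective, and so is restriction to a finite extension of $K$. We call $\xi$ \emph{non-degenerate} if its image in $H(K,\Gamma'')$ is nonzero for every nonzero $p$-divisible quotient $\Gamma''$ of $\Gamma$. This property is preserved by finite extensions of $K$ and by lifting along isogenies.

\begin{lem}\label{extlem}
Let $0\to N_K\to M\to\one\to0$ be an extension of $F$-isocrystals, where $N\in\Isoc(k)$ has negative slopes.
\begin{itemize}
\item[(i)] If all slopes of $N$ are less than $-1$, the extension splits.
\item[(ii)] If all slopes of $N$ lie in $[-1,0)$, there are a connected $p$-divisible group $\Gamma$ with $\mathbb{D}(\Gamma)[1/p]=N^\vee$ and $\dim\Gamma=\delta(N)$, and a class $\xi\in H(K,\Gamma)$, with the following property. The pushout of $M$ to a quotient of $N$ splits over an admissible field $K'\supset K$ if and only if $\xi_{K'}$ vanishes in the corresponding quotient of $\Gamma$.
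\end{itemize}
\end{lem}

\begin{proof}
Part (i) is the familiar bound on slope gaps (compare \cite{DK}); we give the argument. Let $v\in M$ lift $1$, and put $\eta=\nabla v$ and $a=\varphi v-v$. Then $\varphi\eta-\eta=da$. Each $h\in\widetilde{K}$ is uniquely $\sum\varphi(h_I)x^I$ with $0\leq I_j<p$. Define
\[ \psi(h)=h_0,\qquad \psi(h\,d\log x_j)=p^{-1}\psi(h)\,d\log x_j . \]
The operator $\Psi=\varphi_N^{-1}\otimes\psi$ commutes with $d$ and is a left inverse of $\varphi$. By the slope hypothesis it is topologically nilpotent on $N$-valued functions and $1$-forms. From $\eta-\Psi\eta=d\Psi a$ we get $\eta=d\big(\sum_{n\geq1}\Psi^na\big)$. So we may take $v$ horizontal. Then $a\in N$, and since $\varphi-1$ is surjective on $N$ we may also take $\varphi v=v$.

For (ii), the slopes of $N^\vee$ lie in $(0,1]$, which gives $\Gamma$. Choose a module splitting of $0\to\one\to M^\vee\to N^\vee\to0$. For large $n$ the lattice $p^{-n}\widetilde{K}\oplus(\mathbb{D}(\Gamma)\otimes\widetilde{K})$ is stable under $\nabla$, $\varphi$ and $p\varphi^{-1}$, so it is a Dieudonn\'e crystal. Over a field with a finite $p$-basis, the crystalline Dieudonn\'e functor is an anti-equivalence \cite[Main Thm.~1]{dJ}. We obtain an extension $\xi$ of $\mathbb{Q}_p/\mathbb{Z}_p$ by $\Gamma$. The stated property follows from full faithfulness over $K'$ and the torsion-freeness of $H(K',-)$.
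\end{proof}

\subsection{The Main Construction}

\begin{prop}\label{splitprop}
Let $\xi\in H(K,\Gamma)$ be non-degenerate with $\xi_L=0$, and put $r=\dim\Gamma$. There are purely inseparable extensions $K\subset K'\subset K_\infty$ inside $L$, with $K'/K$ finite, such that:
\begin{itemize}
\item[(a)] $\xi$ vanishes over $K_\infty$;
\item[(b)] $d(K_\infty)=d(K)-r$;
\item[(c)] $\Spec K_\infty\to\Spec K'$ is a torsor under a commutative $k$-group scheme whose coordinate ring is $R=k[u_1^{1/p^\infty},\dots,u_r^{1/p^\infty}]/(u_1,\dots,u_r)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\Gamma_n=\Gamma^{(p^{-n})}$, so that Frobenius gives isogenies $\Gamma_{n+1}\to\Gamma_n$. Let $P_n(\xi)$ be the $\Gamma_n[F^n]$-torsor obstructing the lift of $\xi$ to $\Gamma_n$. It has a single point. Its residue field $K_n=K_n(\xi)$ is the smallest extension of $K$ over which $\xi$ lifts to $\Gamma_n$, and we call the lift $\xi_n$. We have $K_{n+1}=K_1(\xi_n)$, and $K_n\subset L$ because $\xi_L=0$.

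The unique $L$-point of $P_1(\xi)$ identifies $P_1(\xi)_L$ with $\Gamma_1[F]_L$. Let
\[ J(\xi)\subset\Gamma_1[F]_L \]
be the closed subscheme corresponding to the base change to $L$ of $P_1(\xi)_{\mathrm{red}}=\Spec K_1$. Its length is $[K_1:K]$.

\vspace{0.5em}
\noindent\textbf{Monotonicity:} We claim that $J(\xi)\subset J(\xi_1)^{(p)}$. By (\ref{frobeq}) the Frobenius pullback of $P_1(\xi)$ is trivial, so $K_1^p\subset K$. Let $\sigma:K_1\to K$ be the $p$-th power map. Applying (\ref{frobeq}) over $K_1$ gives
\[ \mathrm{Frob}_K^*(\sigma^*\xi_1)=\sigma^*(\mathrm{Frob}_{K_1}^*\xi_1)=\sigma^*(\xi_{K_1})=\mathrm{Frob}_K^*\,\xi . \]
Hence $\sigma^*\xi_1=\xi$, and $P_1(\xi)=\sigma^*P_1(\xi_1)$. It follows that $P_1(\xi)_{\mathrm{red}}\subset\sigma^*\big(P_1(\xi_1)_{\mathrm{red}}\big)$. Base change to $L$ proves the claim.

The degrees $[K_{n+1}:K_n]$ are therefore non-decreasing, and they are at most $p^r$. Call $\xi$ \emph{stable} if they are all equal. Replacing $(K,\Gamma,\xi)$ by $(K_n,\Gamma_n,\xi_n)$ for large $n$, we may assume that $\xi$ is stable. This field $K_n$ will be $K'$.

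\vspace{0.5em}
\noindent\textbf{Choosing the Isogeny:} Suppose $\xi$ lifts over $K$ to a class $\xi'$ along an isogeny $\Gamma'\to\Gamma$. Some $F^c:\Gamma_c\to\Gamma$ factors through this isogeny, and so
\[ K_n(\xi)\subset K_n(\xi')\subset K_{n+c}(\xi)\quad\text{for all }n. \]
The successive degrees for $\xi'$ are non-decreasing. The first inclusion, for $n=1$, shows that they are at least the common degree for $\xi$. The second, for large $n$, shows that they are at most that. So $\xi'$ is stable.

One cannot lift along non-trivial isogenies indefinitely. Otherwise we get an infinite strictly decreasing chain of covariant Dieudonn\'e lattices $\Lambda=\Lambda_0\supset\Lambda_1\supset\cdots$, whose intersection $\Lambda_\infty$ has smaller rank. The saturation of $\Lambda_\infty$ defines a nonzero quotient $\Gamma''$ of $\Gamma$. By Chevalley's lemma, each $\Lambda_\infty+p^n\Lambda$ contains some $\Lambda_j$. The image of $\xi$ in $H(K,\Gamma'')$ is then divisible by every $p^n$, hence zero, which contradicts non-degeneracy.

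We may thus assume that $\xi$ is stable and lifts along no non-trivial isogeny.

\vspace{0.5em}
\noindent\textbf{Using the Constants:} By stability and monotonicity, $J(\xi)=J(\xi_n)^{(p^n)}$ for all $n$. The ideal of $J(\xi)$ is a subspace of $\mathcal{O}(\Gamma_1[F])\otimes_kL$, and this equality shows that it is defined over $L^{p^n}$ for all $n$. So it is defined over $\bigcap_nL^{p^n}=k$. Write $J(\xi)=J_L$ with $J\subset\Gamma_1[F]$.

Let $Q=P_1(\xi)_{\mathrm{red}}$. Under the isomorphism $\Gamma_1[F]\times Q\simeq P_1(\xi)\times_KQ$, the subscheme $J\times Q$ corresponds to $Q\times_KQ$; this may be checked after base change along $K_1\subset L$, where it is the definition of $J$. Hence $J+Q\subset Q$, and then $J+J\subset J$. So $J$ is a subgroup scheme and $Q$ is a $J$-torsor. Therefore $P_1(\xi)/J$ has a $K$-point, and by (\ref{liftseq}) the class $\xi$ lifts along $\Gamma_1/J\to\Gamma$. By our choice of $\Gamma$ this forces $J=\Gamma_1[F]$.

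\vspace{0.5em}
\noindent\textbf{Finishing Up:} We have shown that $[K_1:K]=p^r$. By stability $[K_n:K]=p^{nr}$, so $P_n(\xi)=\Spec K_n$ for all $n$. Put $K_\infty=\bigcup_nK_n$. It is a torsor under $\varprojlim\Gamma_n[F^n]$, which gives (c). Over $K_\infty$ the class $\xi$ lifts to every $\Gamma_n$, so it is divisible by every power of $p$, which gives (a). For $n'>n$, the extension $K_{n'}/K_n$ is a torsor under $\Gamma_{n'}[F^{n'-n}]$, so $\Omega^1_{K_{n'}/K_n}$ has dimension $r$. Finite extensions preserve $d$. Hence every transition map $\Omega^1_{K_n}\otimes K_{n'}\to\Omega^1_{K_{n'}}$ has rank $d(K)-r$, and (b) follows on passing to the colimit.
\end{proof}

\subsection{Descent}

To iterate the construction, we must know that passing to $K_\infty$ does not kill more monodromy than intended.

\begin{prop}\label{descprop}
Let $K'\subset K_\infty$ be as in Proposition \ref{splitprop}. For every $F$-isocrystal $M$ over $K'$, the group $U_{K_\infty}(M)$ contains the derived group of $U_{K'}(M)$.
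\end{prop}

\begin{proof}
Put $V=H^0(K_\infty,M)$. The field $K_\infty$ has constants $k$, so $V=\omega(M)^{U_{K_\infty}}$. By (U2) it suffices to show, for every $M$, that $U_{K'}$ preserves $V$ and acts on it through a commutative group.

Let $A=A_{\mathrm{cris}}(R)$. Explicitly, $A$ is the $p$-adic completion of the free $W(k)$-module on the monomials $\prod_iu_i^{\alpha_i}/\lfloor\alpha_i\rfloor!$ with $\alpha_i\in\mathbb{Z}[1/p]_{\geq0}$. The crystalline cohomology of $K_\infty\otimes_kR$ is computed by the de Rham complex over $\widetilde{K}_\infty\widehat\otimes A$ in the directions of a $p$-basis of $K_\infty$. Since $A$ is topologically free,
\[ H^0(K_\infty\otimes_kR,M)=V\otimes_{W(k)}A . \]
The same holds for $R\otimes R$, with $A\widehat\otimes A$ in place of $A$. As $M$ comes from $K'$, pullback along the group action defines a coaction $V\to V\otimes A$, compatible with morphisms and tensor products. Denote its matrix by $\gamma\in\End(V)\otimes A$.

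\emph{A vector fixed by $\gamma$ is fixed by $U_{K'}$.} Indeed $K_\infty\otimes_kR=K_\infty\otimes_{K'}K_\infty$. So the image of such a vector over $K'^{\perf}$ has equal pullbacks to $K'^{\perf}\otimes_{K'}K'^{\perf}$. Sections of a crystal on a ring with a finite $p$-basis satisfy descent along the perfection \cite[Thm.~2.4.2]{Dri}. The vector therefore lies in $H^0(K',M)$.

The matrix $\gamma$ preserves the filtration of $V$ induced by the slope filtration. It is trivial on the graded pieces, because $\gr M$ is already constant over $K'$. So $\det\gamma=1$, and the line $\det V$ in $\bigwedge^{\dim V}\omega(M)$ is fixed by $\gamma$, hence by $U_{K'}$. Thus $U_{K'}$ preserves $V$. We may now replace $M$ by the corresponding subobject and assume $V=\omega(M)$.

Write $\gamma=\sum_j\gamma_j\otimes a_j$ with the $a_j\in A$ linearly independent. Since the group scheme is commutative, the two images of $\gamma$ in $\End(V)\otimes(A\widehat\otimes A)$ commute. The elements $a_i\otimes a_j$ are linearly independent, so the $\gamma_j$ commute with one another. Let $C\subset\End(V)$ be their commutant. The coaction for $\End(M)$ is conjugation by $\gamma$, so it fixes $C$. Hence $U_{K'}(M)$ centralizes $C$. As $C$ contains the $\gamma_j$, it follows that $U_{K'}(M)$ lies in $C$. It therefore centralizes itself.
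\end{proof}

\subsection{Proof of Theorem \ref{axthm}}

We show that $\fu_K/\fu_L$ has slopes in $[-1,0)$, and that there is an admissible field $K^\sharp$ between $K$ and $L$ with
\[ d(K^\sharp)=d(K)-\delta(\fu_K/\fu_L). \]
This suffices, since $\Omega^1_K\otimes L\to\Omega^1_L$ factors through $\Omega^1_{K^\sharp}\otimes L$. We use induction on $\dim\fu_K/\fu_L$, taking $K^\sharp=K$ when this is zero.

Put $U=U_K(M)$ and $U'=U_L(M)\cdot[U,U]$. A proper subgroup of a unipotent group does not surject onto the abelianization, so $N=U/U'$ is a nonzero vector group. We regard it as an object of $\Isoc(k)$ with negative slopes. Let $U$ act on $N\oplus\one$ by $(v,t)\mapsto(v+t\bar{u},t)$, where $\bar{u}$ is the class of $u\in U$. This defines an extension of $\one$ by $N_K$ which splits over $L$, and whose pushout to any nonzero quotient of $N$ is non-split over $K$.

By Lemma \ref{extlem}, the slopes of $N$ lie in $[-1,0)$, and the extension gives a non-degenerate class $\xi$ with $\xi_L=0$. Proposition \ref{splitprop} provides $K'\subset K_\infty\subset L$ with $d(K_\infty)=d(K)-\delta(N)$. The group $U_{K_\infty}(M)$ lies in $U'$ because $\xi$ vanishes over $K_\infty$. It contains $U_L(M)$ by (U3), and it contains $[U,U]$ by (U3) and Proposition \ref{descprop}. So $U_{K_\infty}(M)=U'$. The induction hypothesis for $K_\infty\subset L$ completes the proof. \qed

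\begin{proof}[Proof of Corollary \ref{axcor}]
Let $K\subset L$ be separable closures of the function fields of $Z$ and $Y$. Then $d(K)=\dim Z$ and $d(L)=\dim Y$. The normalization of $\mathcal{O}(Y)$ is a complete Noetherian local domain with residue field $k$, so the function field of $Y$ has constants $k$. The same holds for $L$, as one sees from minimal polynomials. Local coordinates on $S$ generate $\mathcal{O}(Y)$ over $\mathcal{O}(Y)^p$, so $\Omega^1_K\otimes L\to\Omega^1_L$ is surjective. Now apply Theorem \ref{axthm}.
\end{proof}

\section{Limits of Subvarieties}

We return to $k=\overline{\mathbb{F}}_p$ and to the setting of \S\ref{specsec}. Let $(Z_i)$ be a sequence of $e$-dimensional subvarieties of $S$ which is \emph{generic}: every proper closed subset contains only finitely many of them. As $k$ is countable, every Zariski dense collection of subvarieties contains a generic sequence of constant dimension.

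Let $L_i$ be a separable closure of $k(Z_i)$, and choose maps $B\to L_i$ over $S$. We get subalgebras $\fu_i\subset\End V$. The sub-$F$-isocrystals of an object of $\Isoc(k)$ form a compact space, a finite union of products of Grassmannians over $p$-adic division algebras. After passing to a subsequence, the $\fu_i$ therefore all have the same slopes and converge to a subalgebra $\fu_\infty$ with those slopes.

\begin{prop}\label{limitprop}
There is a covering family $\cZ\to T$, with fibres of dimension at least $e$, such that for all $t\in T(k)$, and a suitable lift to $B$ of the geometric generic point of $\cZ_t$,
\[ \delta(\cZ_t)-\dim\cZ_t\leq\delta(\fu_\infty)-e\qquad\text{and}\qquad\fu_{\cZ_t}^{<-1}\subset\fu_\infty . \]
\end{prop}

\begin{proof}
Let $L$ be the ultraproduct of the $L_i$ for a non-principal ultrafilter. It is admissible, and some $e$ of the coordinates on $S$ form a $p$-basis of it. We have a map $B\to L$, which embeds $k(S)$ in $L$ because the sequence is generic.

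\vspace{0.5em}
\noindent\textbf{Monodromy of the Ultraproduct:} We claim that $\fu_L\subset\fu_\infty$. Let $\mathcal{U}\subset\GL(V)$ be the group of automorphisms which preserve the slope filtration and are trivial on the graded pieces. Its coordinate ring is graded by non-negative slopes. The part $P$ of slope at most $D$ is finite-dimensional and stable under translation. Moreover $P=\omega(M')$ for an $F$-isocrystal $M'$ on $S$, namely the corresponding part of the coordinate ring of the scheme of splittings of the slope filtration of $M$.

For a Frobenius-stable subalgebra $\mathfrak{n}\subset\Lie\mathcal{U}$, the invariants $\mathcal{O}(\mathcal{U})^{\mathfrak{n}}$ form a graded polynomial ring on $(\Lie\mathcal{U}/\mathfrak{n})^\vee$. So $\dim P^{\mathfrak{n}}$ depends only on the slopes of $\mathfrak{n}$. It follows that $P^{\fu_i}$ converges to $N:=P^{\fu_\infty}$. Choose morphisms $a_i:N\to P^{\fu_i}$ in $\Isoc(k)$ converging to the inclusion of $N$ in $P$.

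By (U1), $a_i$ lifts to a morphism $\tilde{a}_i:N_{L_i}\to M'_{L_i}$, which becomes $\mathsf{s}\circ a_i$ over $L_i^{\perf}$. Fix a lattice in $N$, and a locally free crystal in $M'$ over a dense open subset of $S$. The splitting $\mathsf{s}$ has bounded denominators, and integrality may be checked over $L_i^{\perf}$. So there is one $c$ such that $p^c\tilde{a}_i$ is a morphism of crystals for almost all $i$. For each $n$, the ultraproduct of the rings $\widetilde{L}_i/p^n$, with their derivations and Frobenius lifts, is $\widetilde{L}/p^n$. The $p^c\tilde{a}_i$ thus define a morphism over $L$ modulo each $p^n$. In the limit, the inclusion $N\subset P$ lifts to a morphism $N_L\to M'_L$.

Hence $U_L(M)$ fixes $P^{\fu_\infty}$. For large $D$ this space generates $\mathcal{O}(\mathcal{U})^{\fu_\infty}$, and the claim follows.

\vspace{0.5em}
\noindent\textbf{Applying Ax--Schanuel:} Let $k'$ be the field of constants of $L$. The compositum $k'\cdot k(S)\subset L$ is the function field of a $k'$-subvariety $Z'\subset S_{k'}$ which dominates $S$. Let $K\subset L$ be its separable closure. Then $K$ and $L$ have the same constants, $d(K)=\dim Z'$, and $\Omega^1_K\otimes L\to\Omega^1_L$ has rank $e$. Theorem \ref{axthm} gives $\dim Z'\geq e$ and
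\[ \delta(\fu_K)-\dim Z'\leq\delta(\fu_L)-e\leq\delta(\fu_\infty)-e,\qquad\fu_K^{<-1}\subset\fu_L\subset\fu_\infty . \]

\noindent\textbf{Spreading Out:} A dense open subset of $Z'$ is the base change of a covering family $\cZ\to T$ along an embedding $k(T)\subset k'$. We may take $T$ and $\cZ$ affine, with $\cZ$ \'etale over an affine space over $T$. Adjoin to $\mathcal{O}(T)$ a transcendence basis of $k'$ over $k(T)$, and let $O$ be the integral closure of the result in $k'$. It is a perfect normal domain with fraction field $k'$, and every $k$-point of $T$ lifts to it.

Let $\Spec B'$ be the connected component of $\Spec B\times_S\cZ\times_T\Spec O$ through which $\Spec K$ maps. It is pro-finite \'etale and surjective over the normal integral scheme $\cZ\times_T\Spec O$. So $B'$ is a domain with a finite $p$-basis, $K$ is a separable closure of its fraction field, and $B'$ maps to a separable closure of $k(\cZ_t)$ for every $t$. Lemma \ref{speclem} gives $\fu_{\cZ_t}\subset\fu_K$, which finishes the proof.
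\end{proof}

\section{Recollections from Monodromy Theory}

We need three known results.

\begin{itemize}
\item[(M1)] For a compatible pair and a subvariety $Z$, the group $\bH_Z$ is semisimple, and $\fh_Z$ is isomorphic to its Lie algebra over an algebraically closed field. See \cite[1.3.9, 3.4.1]{Del80} and \cite[Thm.~1.2.1 and \S3]{DA20}.
\item[(M2)] For an overconvergent $F$-isocrystal with constant Newton polygon on a smooth variety, the monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the overconvergent monodromy group. This is D'Addezio's parabolicity theorem \cite[Thm.~1.1.1]{DA23}.
\item[(M3)] For a lisse sheaf on a smooth family $\cZ\to T$ with geometrically connected fibres, the fibres above a dense open subset of $T$ have the same geometric monodromy group as the geometric generic fibre \cite[Thm.~8.18.2]{Katz90}.
\end{itemize}

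\noindent The group in (M3) is normal in the monodromy group of $\cZ$, and $\bH_Z$ is unchanged by dominant maps. So if $\bH_S$ is almost simple, the general fibres of a covering family have $\bH_{\cZ_t}\in\{1,\bH_S\}$.

\begin{lem}\label{paralem}
Let $M$ be an overconvergent $F$-isocrystal with coefficients in $\mathbb{Q}_p$, not necessarily pure. For every subvariety $Z$ we have $\fu_Z=\fh_Z^{<0}$.
\end{lem}

\begin{proof}
This follows from (M2) and \cite[\S3]{DvH}; here is a direct argument. Shrink $Z$ so that \S\ref{specsec} applies to it. Overconvergent subobjects of tensor constructions on $M$ restrict to subobjects at the generic point, so $\fu_Z\subset\fh_Z$, and hence $\fu_Z\subset\fh_Z^{<0}$. Conversely, let $N$ be an isoclinic component of the space of $\fu_Z$-invariants in a tensor construction. By Lemma \ref{speclem} it spreads out to a subobject over the universal cover of $Z$. This subobject is canonical, so it descends to $Z$. By (M2), $N$ is stable under $\fh_Z^{<0}$. Being isoclinic, it is killed by $\fh_Z^{<0}$. Now apply (U2).
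\end{proof}

The next lemma takes the place of the root-theoretic arguments in \cite{BKU,Urb}. It allows fractional slopes.

\begin{lem}\label{lielem}
Let $\fh=\bigoplus_{\lambda\in\mathbb{Q}}\fh^\lambda$ be a graded simple Lie algebra over an algebraically closed field of characteristic zero, with largest degree greater than $2$. A graded semisimple subalgebra $\fh'$ containing $\fh^{<-1}$ is equal to $\fh$.
\end{lem}

\begin{proof}
The Killing forms pair opposite degrees, so $\fh'$ also contains $\fh^{>1}$. Choose a Cartan subalgebra in $\fh^0$, and positive roots of non-negative degree. The highest root $\theta$ has degree greater than $2$, so the root spaces for $\pm\theta$ lie in $\fh'$. If $\alpha$ is a root with $\langle\alpha,\theta^\vee\rangle=1$, then so is $\theta-\alpha$, and one of the two has degree greater than $1$. The root spaces of that one and of its negative lie in $\fh'$. Bracketing with those for $\mp\theta$ gives the other. Thus $\fh'$ contains every piece of nonzero degree for the grading defined by $\theta^\vee$. These pieces generate a nonzero ideal, so they generate $\fh$.
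\end{proof}

\section{Applications}

\subsection{Proof of Theorem \ref{levelthm}}

The locus $S^\circ$ is open by semicontinuity of Newton polygons. Call $Z$ \emph{exceptional} if $\bH_Z\notin\{1,\bH_S\}$. We prove the following by induction on $\dim S$:
\begin{quote}
If $\bH_S$ is almost simple and the generic level exceeds $2$, then the exceptional subvarieties are not Zariski dense.
\end{quote}
This implies the theorem. Indeed, let $Z'$ be an irreducible component of the closure in $S^\circ$ of the union of the exceptional subvarieties of $S^\circ$. Those contained in $Z'$ are dense in it, so $\bH_{Z'}\neq1$. If $\bH_{Z'}=\bH_S$, the statement applied to the smooth locus of $Z'$ gives a contradiction. So the finitely many $Z'$ are themselves exceptional, and they are the maximal ones.

Suppose, then, that there is a generic sequence $(Z_i)$ of exceptional subvarieties of constant dimension. That dimension is positive.

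\vspace{0.5em}
\noindent\textbf{A Family with Smaller Monodromy:} The isocrystal $M$ is a direct summand of $M_0\otimes\overline{\mathbb{Q}}_p$ for an overconvergent $M_0$ with coefficients in $\mathbb{Q}_p$. Shrink $S$ so that \S\ref{specsec} applies to $M_0$, and form the algebras $\fu_Z\subset\fu_S$ using $M_0$. After extending scalars, restriction to the summand is a graded linear map $\pi:\fu_S\to\fh_S$. By Lemma \ref{paralem}, $\pi(\fu_Z)=\fh_Z^{<0}$ for every $Z$.

By (M1), each $\fh_{Z_i}$ is a proper graded semisimple subalgebra of $\fh_S$. By Lemma \ref{lielem}, $\pi$ does not map $\fu_i^{<-1}$ onto $\fh_S^{<-1}$. Surjectivity is an open condition, so the same is true of $\fu_\infty^{<-1}$. Proposition \ref{limitprop} now gives a covering family, with positive-dimensional fibres, such that $\fh_{\cZ_t}^{<-1}\neq\fh_S^{<-1}$ for all $t$. By (M1) and (M3), its general fibres have finite monodromy.

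\vspace{0.5em}
\noindent\textbf{Passing to the Base:} As long as $\dim\cZ>\dim S$, we can replace $T$ by a component of a general hyperplane section and keep $\cZ\to S$ dominant. So we may assume $\dim T<\dim S$. Replace $\cZ$ by a connected finite \'etale cover on which the image of the fundamental group is torsion-free. Then replace $T$ by its normalization in $k(\cZ)$, and shrink it so that it is smooth and the fibres are again connected. The geometric generic fibre now has trivial monodromy, so $\mathbb{V}|_{\cZ}$ is pulled back from $T$.

Choose a smooth subvariety $T'\subset\cZ$ that is quasi-finite and dominant over $T$. The restriction of $(\mathbb{V},M)$ to $T'$ has connected monodromy group $\bH_S$. Since $S$ was shrunk to have constant Newton polygon, its level is that of $S$. Pull the $Z_i$ back to $\cZ$, take their images in $T$, and pull these back to $T'$, keeping dominant components at each stage. We obtain a Zariski dense collection of subvarieties of $T'$ with connected monodromy groups $\bH_{Z_i}$. This contradicts the induction hypothesis. \qed

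\begin{proof}[Proof of Corollary \ref{hypcor}]
By Deligne's theorem, in the form \cite[Thm.~11.4.9]{KS}, the group $\bH_S$ is the full symplectic or special orthogonal group. The generic hypersurface is ordinary in every characteristic \cite{Ill}, so its slopes are given by its Hodge numbers. As $d\geq n+2$, both $n$ and $n-1$ occur as slopes. The algebra $\fh_S$ is the symmetric square (for $n$ odd) or exterior square (for $n$ even) of the primitive cohomology, with slopes shifted by $-n$. So the generic level is at least $n\geq3$ if $n$ is odd, and at least $n-1\geq3$ if $n$ is even. Apply Theorem \ref{levelthm}.
\end{proof}

\subsection{Proof of Theorem \ref{zpthm}}

Shrink $S$ so that \S\ref{specsec} applies. For (i), choose a generic sequence of constant dimension among the given subvarieties, and apply Proposition \ref{limitprop}, noting that $\delta(\fu_\infty)=\delta(Z_i)$. This argument works for any $F$-isocrystal.

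For (ii), suppose the atypical subvarieties of dimension greater than $e_0$ are dense. Part (i) gives a covering family of such subvarieties. Its fibres satisfy $\delta(\cZ_t)<\delta(S)$, so $\fh_{\cZ_t}\neq\fh_S$. By (M1) and (M3) its general fibres have finite monodromy, contrary to the definition of $e_0$. \qed

\subsection{Serre--Tate Coordinates}

\begin{proof}[Proof of Corollary \ref{stcor}]
Over a formal germ $Y$, the group $A[p^\infty]$ is the extension of $(\mathbb{Q}_p/\mathbb{Z}_p)^g$ by $\mu_{p^\infty}^g$ whose Kummer classes are the $q_j|_Y$ \cite{Katz81}. Thus $\delta(Y)$ is the rank of the $\mathbb{Z}_p$-module that these classes generate.

For (i), let $\mathcal{K}$ be the direct sum of the Kummer isocrystals of the coordinates on $\mathbb{G}_m^m$. It is overconvergent, with unipotent monodromy. Let $Y'\subset S\times\mathbb{G}_m^m$ be the graph of $(q_j)$ on $Y$, and let $Z'$ be its Zariski closure. The transcendence degree in question is $\dim Z'$. We indicate the isocrystal in use by a subscript.

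On $Y'$ the extension classes of $M$ are those of $\mathcal{K}$, so $\delta_{M\oplus\mathcal{K}}(Y')=\delta_{\mathcal{K}}(Y')$. On $Z'$ the connected overconvergent monodromy group of $M$ is semisimple and that of $\mathcal{K}$ is unipotent. By Goursat's lemma, that of $M\oplus\mathcal{K}$ is their product. Since $Z'$ dominates $Z$, Lemma \ref{paralem} gives $\delta_{M\oplus\mathcal{K}}(Z')=\delta_M(Z)+\delta_{\mathcal{K}}(Z')$. By Corollary \ref{axcor} and (U3),
\[ \dim Z'-\dim Y\ \geq\ \delta_M(Z)+\delta_{\mathcal{K}}(Z')-\delta_{\mathcal{K}}(Y')\ \geq\ \delta_M(Z). \]
If $\bH_Z=\Sp_{2g}$, then $\fh_Z^{<0}$ has slope $-1$ and dimension $m$.

For (ii), let $Y$ be as in the statement, with Zariski closure $Z$. The subtorus containing $Y$ has dimension less than $m-\dim S+\dim Y$, and $\delta(Y)$ is at most this dimension. By Corollary \ref{axcor},
\[ \delta(Z)-\dim Z\ \leq\ \delta(Y)-\dim Y\ <\ \delta(S)-\dim S, \]
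so $Z$ is atypical. Finally $e_0=0$. Indeed, a subvariety with finite monodromy has $\delta=0$, so the Serre--Tate coordinates are trivial on its formal branches, and it is a point. Theorem \ref{zpthm}(ii) completes the proof.
\end{proof}

\end{document}
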